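\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[itemize]{leftmargin=*}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\vfd}{\mathbf{v}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
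\newtheorem*{thm*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\begin{document}

\title[Mean curvature flow with controlled genus]{Mean curvature flow of surfaces past singularities \\ with controlled genus, in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mean curvature flow of a closed oriented immersed surface, in any codimension, can be continued for all times as a Brakke flow whose underlying cycles move continuously and almost all of whose time slices are $W^{2,2}$ branched immersions, of nonincreasing genus.

As a consequence, Ilmanen's regularity theorem for tangent flows holds at every singular time, not only at the first one. The flow is built from Dziuk's time-discrete scheme, which is shown to subconverge past singularities.
\end{abstract}

\maketitle

\section{Introduction}

A closed surface moving by mean curvature usually becomes singular in finite time. Brakke \cite{brakke} proposed to continue the motion within the class of varifolds. His solutions are allowed to disappear at any instant, and Ilmanen \cite{ilmreg} later constructed Brakke flows which carry a continuously moving integral cycle. Both theories work in every codimension, as does the level set approach of Ambrosio and Soner \cite{amso}. The price of this generality is that the parametrization is forgotten, and the topology with it.

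For surfaces, topology is a source of regularity. The area formula for the flow bounds the mean curvature in $L^2$, and a bound on the genus turns this into a bound for the whole second fundamental form. In this way Ilmanen \cite{ilmsing} proved in 1995 that tangent flows \emph{at the first singular time} are smooth, possibly branched, self-shrinkers. The argument stops there, because it needs a genus bound for the weak continuation. This leaves the following problem.
\begin{quote}
\emph{Can the mean curvature flow of an immersed surface be continued through its singularities without increasing the genus, and so that all tangent flows are smooth branched surfaces?}
\end{quote}
For embedded surfaces in $\R^3$ the answer is positive and much more is known: see White \cite{whitetop} and Bamler--Kleiner \cite{bk}. These works rest on the avoidance principle, which is not available for immersed surfaces or in higher codimension. To our knowledge the problem has remained open in both cases.

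We give a positive answer in all codimensions. The ambient space $M$ is either $\R^q$ or a closed Riemannian manifold, isometrically embedded in $\R^q$. The next statement combines Theorems \ref{main} and \ref{tangent}.

\begin{thm*}
Let $\Sigma$ be a closed oriented surface, smoothly immersed in $M$, and let $[0,t_*)$ be the maximal interval of its classical mean curvature flow. This flow extends to an integral Brakke flow $(\mu_t)_{t\ge0}$ in $M$, accompanied by integral cycles $(T_t)_{t\ge0}$, with the following properties.
\begin{itemize}
\item The cycles $T_t$ are locally $\frac12$-H\"older continuous in time, for the flat norm.
\item For a.e. $t$, both $\mu_t$ and $T_t$ are induced by one $W^{2,2}$ branched conformal immersion of a closed, possibly disconnected or empty, Riemann surface.
\item On $(t_*,\infty)$, the least genus of such a parametrization agrees a.e. with a nonincreasing function, bounded by the genus of $\Sigma$.
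\item Every tangent flow, at every point and every positive time, is for negative times a smooth, properly immersed branched self-shrinker, counted with multiplicity, of genus at most that of $\Sigma$.
\end{itemize}
\end{thm*}

The first property is what excludes the trivial continuation by the empty surface. We do not claim uniqueness, multiplicity one, or smoothness of the time slices beyond $W^{2,2}$.

The construction uses the time discretization behind Dziuk's algorithm \cite{dziuk}. In $\R^q$ it consists of the linear problems
\[ \frac{X_{k+1}-X_k}{\tau}=\Delta_{h_k}X_{k+1}\quad\text{on }\Sigma, \]
where $h_k$ is the metric induced by $X_k$, slightly enlarged if $X_k$ is not an immersion. The following is Theorem \ref{scheme}.

\begin{thm*}
Along a subsequence of any sequence $\tau\to0$, the discrete solutions converge for all times to an integral Brakke flow with continuously moving cycles. Almost every time slice is a $W^{2,2}$ branched conformal immersion, of genus at most that of $\Sigma$.
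\end{thm*}

The guiding idea comes from the work of Pigati and Rivi\`ere on parametrized stationary varifolds \cite{pr}. They showed that a first variation identity becomes much stronger when it can be \emph{localized in the domain} and confronted with the topology of the plane. Here the mean curvature of $X_k$ is bounded in $L^2$ only up to an error which is small in $H^{-1}$. This does not give a monotonicity formula at small scales. A priori, a definite amount of area could escape into many thin tentacles, and the limit would not even be rectifiable. We rule this out with a variation defined on the domain. A planar domain of small area is close to a tree, and pushing it towards the tree decreases its area at a definite rate. This fact takes the place of the lemma on triods in \cite{pr}. We borrow their principle and their continuity argument, rather than their main theorem.

Other related results are the following.
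\begin{itemize}
\item Error estimates for Dziuk's method and its variants on closed surfaces are due to Kov\'acs--Li--Lubich \cite{kll} and Bai--Li \cite{baili}, among others. They include the discretization in space, which we do not consider, but they require a smooth solution.
\item Compactness for immersions of bounded genus and Willmore energy was proved by Kuwert--Li \cite{kl}, Chen--Li \cite{cl} and Mondino--Rivi\`ere \cite{mr}. Our discrete surfaces need not be immersed, and no bound on their Willmore energy is available.
\item Parametrized limits of almost critical surfaces arise in the viscosity method \cite{rivvisc,prmult,pigati}. There the loss of area is prevented by a curvature penalization and an entropy condition, neither of which is present here.
\item The Teichm\"uller harmonic map flow of Rupflin and Topping \cite{rt} deforms a map into branched minimal immersions of controlled genus. It is a different evolution. Corollary \ref{infinity} gives a conclusion of this kind for mean curvature flow.
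\end{itemize}

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{basic} we introduce parametrized varifolds with square integrable mean curvature and show that they are $W^{2,2}$ branched immersions (Theorem \ref{reg}).
\item In Section \ref{cptsec} we prove the lemma about trees (Lemma \ref{tree}) and deduce the main compactness result (Theorem \ref{cpt}).
\item In Section \ref{schemesec} we prove the convergence of the scheme.
\item In Section \ref{mainsec} we obtain the flow with nonincreasing genus.
\item In Section \ref{appsec} we study its tangent flows and its behaviour at infinite time.
\item The appendix contains a bubble decomposition for measures on Riemann surfaces.
\end{itemize}

\section{First properties of parametrized varifolds with $L^2$ curvature}\label{basic}

Riemann surfaces may be disconnected or empty, and their genus is the sum of the genera of the components. All varifolds are two-dimensional. We identify an integral varifold with its mass measure $\mu$. If its first variation is locally bounded, we write the absolutely continuous part as $-H_\mu\mu$. We use three known facts.
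\begin{itemize}
\item[(F1)] A varifold with locally bounded first variation and a.e. positive density is rectifiable \cite[5.5]{allard}.
\item[(F2)] There is a constant $c_0>0$ such that, if $\mu$ is integral in $B_s(p)$ with first variation $-H_\mu\mu$ and $p\in\operatorname{spt}\mu$, then $s^{-2}\mu(B_s(p))+\int_{B_s(p)}|H_\mu|^2\,d\mu\ge c_0$ \cite[Section 1]{simon}.
\item[(F3)] If $\mu,\mu'$ are integral with locally bounded first variation, then $H_\mu=H_{\mu'}$ at $\mathcal H^2$-a.e. point where both have positive density. Indeed, by \cite{menne}, each is covered up to a null set by countably many $C^2$ surfaces, and its mean curvature agrees a.e. with theirs.
\end{itemize}

For a weakly conformal map $\Phi$ we write $e^{2\lambda}:=\frac12|\nabla\Phi|^2$ in a conformal chart, $dA:=e^{2\lambda}dx$ and $\mu_\Phi:=\Phi_*dA$.

\begin{definition}[weak branched immersion]
A map $\Phi\in W^{2,2}_{loc}\cap W^{1,\infty}_{loc}(S,\R^q)$ on a Riemann surface is a \emph{weak branched immersion} if it is weakly conformal, its Gauss map is in $W^{1,2}_{loc}$ and locally $e^\lambda=|g|e^u$, with $g\not\equiv0$ holomorphic and $u\in C^0\cap W^{1,2}$. Its mean curvature is defined by $\Delta\Phi=e^{2\lambda}H$. If $S$ is closed, we call $\Phi$ \emph{closed} and we let $T_\Phi:=\Phi_\#[S]$.
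\end{definition}

These are the $W^{2,2}$ branched conformal immersions of the introduction. If $\Phi$ is closed, with total branching order $b$ and second fundamental form $\mathrm{I\!I}$, the Gauss--Bonnet formula (see \cite{kl,cl}) reads
\begin{equation}\label{gb}
\int_S|\mathrm{I\!I}|^2\,dA=\int_S|H|^2\,dA-4\pi(\chi(S)+b)\le\int_S|H|^2\,dA+8\pi\genus(S).
\end{equation}

\begin{definition}[parametrized varifold]\label{pardef}
Let $U\subset\R^q$ be bounded and open, let $S$ be a closed Riemann surface and let $\Phi\in W^{1,2}\cap L^\infty(S,\R^q)$ be conformal a.e. on $\Phi^{-1}(U)$. We say that $\Phi$ is a \emph{parametrized varifold with $L^2$ curvature in $U$} if there exists $H\in L^2(dA)$ such that
\begin{equation}\label{loc}
\int_S\ang{\nabla\Phi,\nabla(\zeta\,Y(\Phi))}\,dx=-\int_S\zeta\,Y(\Phi)\cdot H\,dA
\end{equation}
for all $\zeta\in C^\infty(S)$ and $Y\in C^\infty_c(U,\R^q)$.
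\end{definition}

By the area formula (see \cite[Lemma A.2]{pr}), $\mu_\Phi$ is an integral varifold in $U$. The choice $\zeta=1$ shows that it has mean curvature in $L^2$. The freedom to choose $\zeta$ is the localization in the domain. The next proof adapts \cite[Proposition 2.4]{pr}.

\begin{proposition}[continuity]\label{cont}
There is an open set $S_U\subseteq S$, equal to $\Phi^{-1}(U)$ up to a null set, on which $\Phi$ has a continuous representative. The map $\Phi:S_U\to U$ is proper.
\end{proposition}

\begin{proof}
Let $d:=\dist(\cdot,\R^q\setminus U)$, and fix $z\in S$ and $s>0$. By the Courant--Lebesgue lemma there is a disc $\omega\ni z$ such that the trace of $\Phi$ on $\de\omega$ takes values in a ball $B_s(p)$ and $\int_\omega(s^{-2}+|H|^2)\,dA<c_0$. If $Y$ vanishes on $B_s(p)$, then $Y(\Phi)\in W^{1,2}_0(\omega)$ and we can let $\zeta\to1_\omega$ in \eqref{loc}. So the varifold induced by $\Phi|_\omega$ has mean curvature in $L^2$ on $U\setminus\bar B_s(p)$, with squared norm at most $\int_\omega|H|^2\,dA$. By (F2) it vanishes on
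\[ O:=\{d>s\}\setminus\bar B_{2s}(p). \]
Hence $\dist(\Phi,\R^q\setminus O)$ has zero gradient on $\omega$ and zero trace, so that $\Phi\notin O$ a.e. on $\omega$.

If $d(p)>3s$, the sets $\bar B_{2s}(p)$ and $\{d\le s\}$ have positive distance. Since $\omega$ is connected, we get $\Phi\in\bar B_{2s}(p)$ a.e. on $\omega$. If $d(p)\le3s$, then $d(\Phi)\le5s$ a.e. on $\omega$. As $s$ is arbitrary, $d(\Phi)$ has a continuous representative, and so does $\Phi$ on $S_U:=\{d(\Phi)>0\}$. Properness follows from the compactness of the sets $\{d(\Phi)\ge s\}$.
\end{proof}

\begin{thm}[regularity]\label{reg}
On each component of $S_U$, the map $\Phi$ is either constant or a weak branched immersion.
\end{thm}

\begin{proof}
On $S_U$ we have $\Delta\Phi=e^{2\lambda}H$, with $e^\lambda H\in L^2$. By connectedness, it is enough to prove the alternative on a small coordinate disc $D$ about any given point.

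\emph{Step 1.} Let $H^\top$ be the tangential part of $H$ and set
\[ K:=H+H^\top,\qquad\Omega_\alpha:=\tfrac12(K\otimes\de_\alpha\Phi-\de_\alpha\Phi\otimes K). \]
Then $\Omega_\alpha\in L^2$ is antisymmetric and, by conformality, $\sum_\alpha\Omega_\alpha\de_\alpha\Phi=e^{2\lambda}(K-\frac12K^\top)=\Delta\Phi$. Solutions of such systems are in $W^{2,p}_{loc}$ for all $p<2$, by \cite{rivcons} and \cite[Theorem 1.1]{st}. In particular $\xi:=\de\Phi\in L^4(D,\C^q)$, where $\de=\de_z$ and $\db=\de_{\bar z}$. Moreover $\db\xi=B\xi$ for a matrix field $B$, whose $L^2$ norm is small if $D$ is small. Assume that $\xi\not\equiv0$ on $D$.

\emph{Step 2.} We show that $\xi\neq0$ a.e. and that the Gauss map is in $W^{1,2}_{loc}$. The Cauchy transform $\mathcal C$ is bounded from $L^{4/3}(D)$ to $L^4(D)$, with a bound independent of $D$, and $\xi_0:=\xi-\mathcal C(B\xi)$ is holomorphic. Choose $B_k\in C^\infty_c(D)$ converging to $B$ in $L^2$. The maps $\xi_k:=(1-\mathcal CB_k)^{-1}\xi_0$ converge to $\xi$ in $L^4$, and we can assume that they converge a.e. They solve $\db\xi_k=B_k\xi_k$, so they are smooth.

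Let $Z:=(\xi_k,1/k)\in\C^{q+1}\setminus\{0\}$ and let $N_k$ be the Hermitian projection onto the line $\C Z$. A direct computation gives the Pl\"ucker type identity
\begin{equation}\label{plucker}
\db\de\log|Z|^2=\frac{|(1-N_k)\de Z|^2}{|Z|^2}-\frac{|(1-N_k)\db Z|^2}{|Z|^2}+2\operatorname{Re}\de\Big(\frac{\bar Z\cdot\db Z}{|Z|^2}\Big).
\end{equation}
Since $|\db Z|\le|B_k||Z|$, the second term on the right is bounded in $L^1$, and the third is the divergence of a field bounded in $L^2$. Thus $\log|Z|^2=s_k+p_k$, with $s_k$ subharmonic and $p_k$ bounded in $L^1(D)$.

The positive parts of $s_k$ are bounded in $L^1$. By Egorov's theorem, $\int_Es_k$ is bounded below for some compact $E\subset D$ of positive measure. The compactness theorem for subharmonic functions then shows that $s_k$, and hence $\log|Z|^2$, is bounded in $L^1_{loc}$. By Fatou's lemma $\xi\ne0$ a.e. Testing \eqref{plucker} with a cut-off function, we see that its first term is bounded in $L^1_{loc}$ too. So $N_k$ is bounded in $W^{1,2}_{loc}$ and $\xi\otimes\bar\xi/|\xi|^2\in W^{1,2}_{loc}$. The imaginary part of this matrix is, up to a constant factor, the oriented tangent plane.

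\emph{Step 3.} On a smaller disc the Gauss map has small energy. By \cite[Lemma 5.1.4]{helein} there is a positive orthonormal tangent frame $e_1,e_2\in W^{1,2}$ such that $e_1\cdot\nabla e_2=(-\de_2\beta,\de_1\beta)$ for some $\beta\in W^{1,2}$. Since $\Delta\beta$ is a sum of Jacobians, $\beta$ is continuous by Wente's lemma. Write $\xi=f(e_1-ie_2)$, so that $2f=\xi\cdot(e_1+ie_2)$. From $\xi\cdot\xi=0$ we see that the real vector $\db\xi$ is normal. Therefore
\[ \db f=i(e_1\cdot\db e_2)f=-(\db\beta)f. \]
So $g:=e^\beta f$ is holomorphic and $\xi=ge^{-\beta}(e_1-ie_2)\in W^{1,2}_{loc}\cap L^\infty_{loc}$.
\end{proof}

\begin{lemma}[the two mean curvatures agree]\label{locality}
If $\Phi:S\to U$ is a proper weak branched immersion and $\mu=\mu_\Phi$, then $H=H_\mu\circ\Phi$ a.e.
\end{lemma}

\begin{proof}
For a disc $\omega\Subset S$, the first variation of $\Phi_*(1_\omega dA)$ is the sum of $-\Phi_*(1_\omega H\,dA)$ and a finite measure carried by the $\mathcal H^2$-null set $\Phi(\de\omega)$. By (F3) we get $\int_\omega H\,dA=\int_\omega H_\mu(\Phi)\,dA$, and $\omega$ is arbitrary.
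\end{proof}

\section{Compactness of almost immersed surfaces}\label{cptsec}

\subsection{A topological lemma about trees}

The fact that a planar surface of small area is close to a tree is familiar from the theory of Urysohn width (see \cite[Appendix 1]{gromov}). We need a version in which the map factoring through the tree has Lipschitz constant strictly less than $2$.

\begin{lemma}[collapse onto a tree]\label{tree}
Let $D$ be a compact Riemannian disc or annulus, of area at most $b$, and let $X:D\to\R^q$ be $1$-Lipschitz. If $D$ is an annulus, assume that $\diam X(\Gamma)\le2\sqrt b$ for one of its boundary circles $\Gamma$. Then there is a Lipschitz map $w:D\to\R^q$ such that
\[ |X-w|\le12\sqrt b,\qquad|dw|\le\tfrac32,\qquad\operatorname{rank}dw\le1\quad\text{a.e.} \]
\end{lemma}

\begin{proof}
If $D$ is a disc, let $\Gamma$ be one point. Let $r$ be the intrinsic distance from $\Gamma$, and set $L:=4\sqrt b$. Boundaries of subsets are taken relative to $D$.

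\emph{Step 1.} We claim that, if $t\ge L$ and $O$ is a component of $\{r>t\}$, then $\diam X(\de O)\le L/2$.

Otherwise there are $x,y\in\de O$, a number $\ell\in(2\sqrt b,2t)$ and a $1$-Lipschitz function $f$ on $D$ with $f(x)=0$ and $f(y)\ge\ell$. Fix $\varepsilon>0$ with $\ell-2\varepsilon>2\sqrt b$. Form a loop from a shortest path from $\Gamma$ to $x$, a path from $x$ to $y$ in $\{r>t-\varepsilon\}$, a shortest path from $y$ to $\Gamma$, and a path in $\Gamma$.

For $\varepsilon<s<\ell/2$, this loop crosses $\{r=t-s\}$ exactly twice, once with $f\le s$ and once with $f\ge\ell-s$. So its image under $G:=(r,f):D\to\R^2$ has winding number $\pm1$ about every point of the triangle
\[ \triangle:=\{(t-s,z):\varepsilon<s<z<\ell-s\}. \]
Now $H_1(\Gamma)\to H_1(D)$ is onto and $G(\Gamma)$ lies in a line. Hence the image of any loop in $D$ has winding number zero about any point outside $G(D)$. It follows that $\triangle\subseteq G(D)$. But the Jacobian of $G$ is at most $1$, while $\triangle$ has area $(\ell-2\varepsilon)^2/4>b$. This is a contradiction.

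\emph{Step 2.} Fix $c_0\in X(\Gamma)$. For $i\ge1$, define $c_i:\{r>iL\}\to\R^q$ to be constant on each component $O$, with a value in $X(\de O)$. A shortest path from $z\in O$ to $\Gamma$ meets $\de O$ after a length $r(z)-iL$. By Step 1,
\begin{equation}\label{ci}
|X(z)-c_i(z)|\le r(z)-iL+L/2,
\end{equation}
and this holds for $i=0$ as well. The function $c_{i-1}$ is constant on $\bar O$. Applying \eqref{ci} with $i-1$, at a point of $\de O$ where $X=c_i|_O$, we get $|c_i-c_{i-1}|\le3L/2$. Let
\[ w:=c_0+\sum_{i\ge1}\min\{(r/L-i)^+,1\}\,(c_i-c_{i-1}). \]
The sum is finite. Each term is Lipschitz, because $c_i-c_{i-1}$ is bounded and is locally constant where its coefficient is nonzero. A.e. on $\{iL<r<(i+1)L\}$ we have $dw=L^{-1}(c_i-c_{i-1})\otimes dr$, for $i\geq 1$, and $dw=0$ a.e. elsewhere. Finally, where $iL<r\le(i+1)L$ we have $|w-c_i|\le3L/2$, so \eqref{ci} gives $|X-w|\le3L$. The same bound is clear where $r\le L$.
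\end{proof}

\subsection{The compactness theorem}

\begin{definition}[admissible sequence]\label{admdef}
A \emph{datum} $\mathbf X=(S,h,X,V)$ consists of a closed Riemann surface $S$, a conformal metric $h$ with nonnegative integrable conformal factor and area measure $\nu$, a map $X\in W^{1,2}\cap C^0(S,\R^q)$ with $X^*g_{\R^q}\le h$ a.e., and a field $V\in L^2(\nu,\R^q)$. We denote by $J\in[0,1]$ the Jacobian of $X$ and by $Q:=dX\,dX^*$ the associated symmetric $q\times q$ matrix, both computed with respect to $h$.

A sequence of data is \emph{admissible} in an open set $U\subseteq\R^q$ if the following hold.
\begin{itemize}
\item[(A1)] The genus and the number of components of $S_j$ are bounded, as are $\|X_j\|_{L^\infty}$ and $\int(1+|V_j|^2)\,d\nu_j$.
\item[(A2)] $\int_{X_j^{-1}(U)}(1-J_j)\,d\nu_j\to0$.
\item[(A3)] There are $\varepsilon_j\to0$ such that, for all $v\in W^{1,2}\cap L^\infty(S_j,\R^q)$ vanishing outside $X_j^{-1}(U)$,
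\[ \Big|\int(\ang{dX_j,dv}+V_j\cdot v)\,d\nu_j\Big|\le\varepsilon_j(\|v\|_{L^\infty}+\|dv\|_{L^2}). \]
\end{itemize}
Dirichlet integrals are understood with respect to the conformal structure.
\end{definition}

A closed weak branched immersion is a datum, with the induced metric and $V=H$. In this case $Q$ is the projection onto the tangent plane.

To treat curved ambient spaces, we extend the nearest point projection onto $M$ to a smooth compactly supported map $\Pi:\R^q\to\R^q$ and we let
\[ F(x,Q):=-\sum_{a,b}Q_{ab}\,\de_a\de_b\Pi(x), \]
with $F:=0$ if $M=\R^q$. For a datum and a smooth function $\phi\ge0$ on $\R^q$ we set
\[ \BB(\mathbf X,\phi):=\int_S\big(-\phi(X)V+(1-Q)\nabla\phi(X)\big)\cdot\big(V+F(X,Q)\big)\,d\nu. \]
By Lemma \ref{locality}, for a closed weak branched immersion $\BB(\Phi,\phi)$ depends only on $\mu_\Phi$ and $\phi$.

\begin{thm}[compactness]\label{cpt}
Let $(\mathbf X_j)$ be admissible in $U$, with $\genus(S_j)\le\gamma$, and assume that $(X_j)_*\nu_j\weakto\mu$ in $U$.
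\begin{itemize}
\item[(i)] For every open $U'\Subset U$ there is a proper weak branched immersion $\Phi:S'\to U'$ with $\genus(S')\le\gamma$ and $\mu=\mu_\Phi$ in $U'$.
\item[(ii)] If $U=\R^q$, there is a closed weak branched immersion $\Phi$ of genus at most $\gamma$ with $\mu=\mu_\Phi$ and, along a subsequence,
\[ (X_j)_\#[S_j]\weakto T_\Phi,\qquad\limsup_{j\to\infty}\BB(\mathbf X_j,\phi)\le\BB(\Phi,\phi)\quad\text{for all }\phi\ge0. \]
\end{itemize}
\end{thm}

\begin{proof}
Fix an open set $U_1$ with $U'\Subset U_1\Subset U$ and a function $\psi\in C^\infty_c(U,[0,1])$ equal to $1$ on $U_1$. In case (ii), $U'$ is a ball containing the closure of the union of all images. The measures $\sigma_j:=(1+|V_j|)\nu_j$ have bounded mass. We pass to subsequences freely. The constants $C$ depend only on $\psi$ and on the bounds in (A1).

\emph{Step 1: the limit varifold.} We can assume that $(X_j,Q_j)_*\nu_j\weakto\vfd$ and $(X_j,Q_j)_*(V_j\nu_j)\weakto V\vfd$, where
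\begin{equation}\label{lsc}
\int\phi|V|^2\,d\vfd\le\liminf_{j\to\infty}\int\phi(X_j)|V_j|^2\,d\nu_j\quad\text{for all }\phi\ge0.
\end{equation}
Both singular values of $dX_j$ lie in $[J_j,1]$. So, by (A2), over $U$ the measure $\vfd$ is carried by orthogonal projections of rank two, and is a varifold with mass measure $\mu$. Using (A3) with $v=Y(X_j)$, we find $\delta\vfd(Y)=-\int V\cdot Y\,d\vfd$ for $Y\in C^\infty_c(U,\R^q)$. Thus $\vfd$ has mean curvature in $L^2(\mu)$.

In order to identify $\mu$ and the limit current, we may assume that $X_j$ and $h_j$ are smooth and $h_j>0$. Indeed, approximate $X_j$ in $W^{1,2}\cap C^0$ by a smooth map $X'$. Then approximate the conformal factor $\rho$ of $h_j$ in $L^1$ by a smooth $\rho'>0$ for which $X'$ is $1$-Lipschitz, and let $V':=V_j\sqrt{\rho/\rho'}$. Then $V'\rho'$ is close to $V_j\rho$ in $L^1$. If the approximations are fine enough, the new sequence has the same limit measure and current, and it is admissible in a neighborhood of $\operatorname{spt}\psi$.

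\emph{Step 2: the basic inequality.} Suppose that $D_j\subseteq S_j$ satisfies the hypotheses of Lemma \ref{tree} with a fixed $b$, and let $w_j$ be the resulting map. Then $\ang{dX_j,dw_j}\le\frac32$, so
\[ \ang{dX_j,d(X_j-w_j)}\ge2J_j-\tfrac32=\tfrac12-2(1-J_j). \]
Let $\eta_j\in W^{1,2}(D_j,[0,1])$ vanish near $\de D_j$ and have bounded Dirichlet energy. The fields $v=\eta_j\psi(X_j)(X_j-w_j)$ are bounded and have bounded energy. Hence (A2) and (A3) give
\begin{equation}\label{key}
\int\eta_j\psi(X_j)\,d\nu_j\le C\sqrt b\,\Big(\int|d\eta_j|\,d\nu_j+\int\eta_j\,d\sigma_j\Big)+o(1).
\end{equation}

\emph{Step 3: the necks.} Fix $a\in(0,1)$ and apply Lemma \ref{decomp}. It gives a closed Riemann surface $S$ of genus at most $\gamma$, a finite set $P\subset S$, embeddings $\varphi_j$, a limit measure $\nu_\infty$ on $S\setminus P$, and finitely many necks of mass at most $a$.

Consider one neck $[0,\ell_j]\times S^1$. Its ends have infinitesimal area, so for some $s_j\in(0,1)$ the length of $X_j(\{s_j\}\times S^1)$ tends to zero. Apply \eqref{key} on $[s_j,\ell_j]\times S^1$ with $b=2a$. Take for $\eta_j$ a cut-off function of bounded slope, supported in $[1,\ell_j-1]$ and equal to $1$ on $[2,\ell_j-2]$. Then $\int|d\eta_j|\,d\nu_j\to0$ by Cauchy--Schwarz. Summing over the necks, which are disjoint, we get
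\begin{equation}\label{necks}
\limsup_{j\to\infty}\int_{\text{necks}}\psi(X_j)\,d\nu_j\le C\sqrt a.
\end{equation}

\emph{Step 4: the defect measure.} We pull everything back to $S\setminus P$ by $\varphi_j$ and compute in conformal charts of $S$. Since the conformal structures converge, this produces only $o(1)$ errors below. We can assume that $X_j\to\Phi$ a.e. and weakly in $W^{1,2}_{loc}(S\setminus P)$. The map $\Phi$ is bounded and has finite energy, so $\Phi\in W^{1,2}(S)$. We can also assume that, on $S\setminus P$,
\[ \sigma_j\weakto\sigma,\qquad\psi(X_j)|\nabla(X_j-\Phi)|^2dx\weakto\kappa. \]
Note that $|\nabla\Phi|^2dx\le2\nu_\infty\le2\sigma$. Let $D\Subset S\setminus P$ be a disc with $\nu_\infty(\bar D)<b\le1$, let $\zeta\in C^\infty_c(D,[0,1])$ and set $\theta:=b^{1/4}$. We claim that
\begin{equation}\label{defect}
\int\zeta\,d\kappa\le C\theta\int\zeta\,d\sigma.
\end{equation}

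First apply \eqref{key} with $\eta_j=\zeta\chi_j$, where $\chi_j:=\min\{|X_j-\Phi|/\theta,1\}$. Since $\chi_j\to0$ in $L^2(dx)$, the term containing $d\zeta$ tends to zero. The other terms on the right are at most $C\sqrt b\,\theta^{-1}\int\zeta\,d\sigma+o(1)$. The sets $E_j:=D\cap\{|X_j-\Phi|\ge\theta\}$ have infinitesimal Lebesgue measure, so $\int_{E_j}|\nabla\Phi|^2dx\to0$. Therefore
\[ \int_{E_j}\zeta\psi(X_j)|\nabla(X_j-\Phi)|^2\,dx\le C\theta\int\zeta\,d\sigma+o(1). \]

On $D\setminus E_j$ we use a truncation, in the spirit of \cite{bm}. Let $R_j$ be the composition of $X_j-\Phi$ with the nearest point projection onto $\bar B_\theta(0)$. Then $R_j\weakto0$ in $W^{1,2}(D)$. Using (A3) with $v=\zeta\psi(X_j)R_j$ gives
\[ \int\zeta\psi(X_j)\ang{\nabla X_j,\nabla R_j}\,dx\le C\theta\int\zeta\,d\sigma+o(1). \]
Here $\nabla X_j$ can be replaced with $\nabla(X_j-\Phi)$, because $\psi(X_j)\nabla\Phi$ converges strongly in $L^2$. The projection is a monotone map, so $\ang{\nabla(X_j-\Phi),\nabla R_j}\ge1_{D\setminus E_j}|\nabla(X_j-\Phi)|^2$. This proves \eqref{defect}.

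Consequently $\kappa\le Cb^{1/4}\sigma$ on the open set $\{z:\nu_\infty(\{z\})<b\}$. Letting $b\to0$, and then taking $b=a$, we conclude that
\begin{equation}\label{atomic}
\kappa\text{ is purely atomic},\qquad\kappa(S\setminus P)\le Ca^{1/4}.
\end{equation}

\emph{Step 5: the limit map.} We check that $\Phi$ satisfies Definition \ref{pardef} in $U_1$. As $\kappa$ is singular, $\nabla X_j\to\nabla\Phi$ locally in measure on $\Phi^{-1}(U_1)$. By (A2), $\Phi$ is conformal a.e. on this set.

Write $\nu_j=e^{2\lambda_j}dx$. We can assume $e^{\lambda_j}V_j\weakto f$ in $L^2_{loc}$, and we let $H:=e^{-\lambda}f$ where $\nabla\Phi\ne0$. This does not depend on the chart, and $H\in L^2(dA)$. Fix $Y\in C^\infty_c(U_1,\R^q)$. By (A2), every weak limit of $|Y(X_j)|^2(e^{\lambda_j}-e^\lambda)^2dx$ is bounded by a multiple of $\kappa$. We now pass to the limit in (A3) with $v=\zeta Y(X_j)$, for $\zeta\in C^\infty_c(S\setminus P)$, and obtain
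\[ \int\ang{\nabla\Phi,\nabla(\zeta Y(\Phi))}\,dx+\int\zeta\,Y(\Phi)\cdot H\,dA=\int\zeta\,d\kappa_Y, \]
where $\kappa_Y$ is a signed measure, absolutely continuous with respect to $\kappa$. The left-hand side tends to zero along logarithmic cut-off functions $\zeta$ shrinking to a point. So $\kappa_Y$ has no atoms, and it vanishes by \eqref{atomic}. The same cut-off functions extend the identity across $P$. This proves \eqref{loc}.

\emph{Step 6: no area is lost.} Let $\mu^a$ be the restriction of $\mu_\Phi$ to $U_1$. For $g\in C_c(U_1,[0,1])$, (A2) and Lemma \ref{decomp} give
\begin{equation}\label{balance}
\int g\,d(\mu-\mu^a)=\lim_{j\to\infty}\Big(\frac12\int_{K_j}g(X_j)|\nabla(X_j-\Phi)|^2\,dx+\int_{\text{necks}}g(X_j)\,d\nu_j\Big).
\end{equation}
By \eqref{necks} and \eqref{atomic}, $\mu-\mu^a$ is a nonnegative measure on $U_1$ of mass at most $Ca^{1/4}$.

The measure $\mu$ does not depend on $a$. On $U_1$ it is thus a limit in total variation of integer rectifiable measures, so it is integer rectifiable. By (F1), $\vfd$ is the corresponding integral varifold. Now $\mu-\mu^a$ is also an integral varifold in $U_1$, and by (F3) its first variation is $-H_\mu(\mu-\mu^a)$. Both its mass and $\int_{U_1}|H_\mu|^2\,d(\mu-\mu^a)$ tend to zero with $a$. By (F2), it vanishes on $U'$ when $a$ is small.

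Fix such an $a$. Restrict $\Phi$ to the preimage of $U'$ and discard the components where it is constant. Proposition \ref{cont} and Theorem \ref{reg} then give (i).

In case (ii) we have $S_{U_1}=S$, so $\Phi$ is closed. By \eqref{balance}, the necks have infinitesimal area and $X_j\to\Phi$ strongly in $W^{1,2}_{loc}(S\setminus P)$. Hence the currents converge. Finally, $V=H_\mu$ because $\vfd$ is rectifiable. The term of $\BB$ which is quadratic in $V_j$ is upper semicontinuous by \eqref{lsc}, and the other terms converge by Step 1. Lemma \ref{locality} identifies the resulting bound with $\BB(\Phi,\phi)$.
\end{proof}

\section{Convergence of the discrete flow}\label{schemesec}

We denote the flat norm in $\R^q$ by $\FF$, and we write $\mu(\phi)$ for $\int\phi\,d\mu$.

\begin{definition}[parametrized Brakke flow]\label{flowdef}
A \emph{parametrized Brakke flow} is a family $(\mu_t,T_t)_{t\ge0}$ of Radon measures and integral $2$-cycles in $\R^q$, with masses and supports bounded locally in time, such that:
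\begin{itemize}
\item $\mu_0$ is supported in $M$, and $t\mapsto T_t$ is locally $\frac12$-H\"older for $\FF$;
\item for a.e. $t$ we have $(\mu_t,T_t)=(\mu_{\Phi_t},T_{\Phi_t})$ for a closed weak branched immersion $\Phi_t$, and $t\mapsto\int|H_{\mu_t}|^2\,d\mu_t$ is locally integrable;
\item for all $0\le s<t$ and all smooth $\phi\ge0$,
\begin{equation}\label{brakke}
\mu_t(\phi)-\mu_s(\phi)\le\int_s^t\BB(\Phi_r,\phi)\,dr.
\end{equation}
\end{itemize}
We let $\gamma(t)$ be the least genus of a closed weak branched immersion inducing $(\mu_t,T_t)$, with $\gamma(t)=\infty$ if there is none.
\end{definition}

\begin{proposition}[the flow stays in $M$]\label{stay}
For such a family, $(\mu_t)$ is an integral Brakke flow in $M$.
\end{proposition}

\begin{proof}
Assume that $M$ is closed. Let $\phi$ be smooth, equal to $\frac12\dist(\cdot,M)^2$ near $M$ and positive elsewhere. Since $H$ is normal, integration by parts gives
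\[ \BB(\Phi_t,\phi)=\int\big(-\phi H\cdot(H+F)-\tr(Q\nabla^2\phi)+\nabla\phi\cdot F-Q\nabla\phi\cdot F\big)\,dA. \]
The first term is at most $C\phi$. Near $M$ we have $\nabla\phi=x-\Pi(x)$ and $\nabla\phi\cdot d\Pi(e)=0$ for every vector $e$. Differentiate the last identity in the direction $e$. If $e_1,e_2$ is an orthonormal basis of the tangent plane, we find
\[ -\tr(Q\nabla^2\phi)+\nabla\phi\cdot F=-\sum_\alpha|e_\alpha-d\Pi(e_\alpha)|^2,\qquad|Q\nabla\phi|^2\le2\phi\sum_\alpha|e_\alpha-d\Pi(e_\alpha)|^2. \]
So the integrand is at most $C\phi$ near $M$. The same is trivially true on bounded sets away from $M$. By \eqref{brakke} and Gronwall's lemma, $\mu_t(\phi)=0$ for all $t$.

Hence $\Phi_t=\Pi\circ\Phi_t$. Taking the Laplacian, we see that $H+F=d\Pi(H)$ is the mean curvature $H^M$ of $\Phi_t$ in $M$. Thus, for both choices of $M$, inequality \eqref{brakke} is Brakke's inequality
\begin{equation}\label{brakkeM}
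\mu_t(\phi)-\mu_s(\phi)\le\int_s^t\int\big(-\phi|H^M|^2+\nabla\phi\cdot H^M\big)\,d\mu_r\,dr.
\end{equation}
The version with time-dependent test functions follows by Riemann sums.
\end{proof}

The next lemma will be applied both to discrete and to exact flows. Its proof follows the scheme of Brakke's compactness theorem (see \cite[Section 7]{ilmreg}), with Theorem \ref{cpt} in place of Allard's compactness theorem.

\begin{lemma}[limits of approximate flows]\label{closure}
Let $(\mu^j_t,T^j_t)_{t\ge0}$ be measures and integral cycles, with $\mu^j_0$ converging to a measure supported in $M$. Suppose that, for a.e. $t$, they equal $X_*(J\nu)$ and $X_\#[S]$ for a datum $\mathbf X^j_t$ with domain $S^j_t$. Suppose that there are measurable functions $W_j(t)\ge\int|V|^2\,d\nu$ such that the following hold on every bounded time interval.
\begin{itemize}
\item[(a)] The supports and masses of $\mu^j_t$ and $T^j_t$, the areas $\nu(S^j_t)$ and the integrals $\int W_j\,dt$ are uniformly bounded.
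\item[(b)] For a.e. $t$, every subsequence of $(\mathbf X^j_t)$ along which $W_j(t)$ is bounded is admissible in $\R^q$.
\item[(c)] For $s<t$ there are $s_j\to s$ and $t_j\to t$ such that, for all smooth $\phi\ge0$,
\[ \mu^j_t(\phi)-\mu^j_s(\phi)\le\int_{s_j}^{t_j}\BB(\mathbf X^j_r,\phi)\,dr+o(1). \]
\item[(d)] $\FF(T^j_t-T^j_s)\le C|t-s|^{1/2}+o(1)$.
\end{itemize}
Then a subsequence converges, for every $t$, to a parametrized Brakke flow. Moreover $\gamma(t)\le\limsup_j\genus(S^j_t)$ for a.e. $t$.
\end{lemma}

\begin{proof}
If $\phi>0$, then $\BB(\mathbf X^j_t,\phi)\le C_\phi$, so $\mu^j_t(\phi)-C_\phi t$ is asymptotically nonincreasing in $t$. Helly's selection argument, applied to a countable dense family of such $\phi$, gives a subsequence with $\mu^j_t\weakto\mu_t$ for all $t$. By (d) and the compactness theorem for integral cycles \cite{ff}, we can also assume that $T^j_t\to T_t$ for all $t$, and the H\"older bound passes to the limit.

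By Fatou's lemma, $\liminf_jW_j$ is locally integrable. For a.e. $t$ we can thus apply Theorem \ref{cpt} along a subsequence realizing $\liminf_jW_j(t)$. This gives $\Phi_t$, the bound on $\gamma(t)$ and, by \eqref{lsc}, the estimate $\int|H_{\mu_t}|^2\,d\mu_t\le\liminf_jW_j(t)$.

Fix $\phi\ge0$ and $\varepsilon>0$, and let $G_j(r):=\BB(\mathbf X^j_r,\phi)-\varepsilon W_j(r)$. Since $\BB(\mathbf X^j_r,\phi)\le C(1+W_j(r)^{1/2})$, the functions $G_j$ are uniformly bounded above. For the same reason, $W_j(r)$ is bounded along any subsequence on which $G_j(r)$ is bounded below. Theorem \ref{cpt} then gives $\limsup_jG_j(r)\le\BB(\Phi_r,\phi)$ for a.e. $r$, because the right-hand side depends only on $\mu_r$. By (c) and Fatou's lemma, \eqref{brakke} holds up to an error $C\varepsilon$, and $\varepsilon$ is arbitrary.
\end{proof}

We now define the scheme. Let $\Phi_0:\Sigma\to M$ be a closed weak branched immersion. For $\tau\in(0,1)$ choose smooth maps $X_0=X_0^\tau:\Sigma\to\R^q$ which converge to $\Phi_0$ in $W^{1,2}\cap C^0$ as $\tau\to0$. If $\Phi_0$ is smooth we can take $X_0=\Phi_0$.

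Given a smooth map $X_k$, of area $A_k$, choose a smooth metric $h_k\ge X_k^*g_{\R^q}$ of area at most $A_k+\tau^2$. For instance, one can add to $X_k^*g_{\R^q}$ a small multiple of a fixed metric. If $X_k$ is an immersion, the induced metric is allowed. Let $X_{k+1}$ be the unique solution, which is smooth, of the linear equation
\begin{equation}\label{dziuk}
X_{k+1}-\tau\Delta_{h_k}X_{k+1}=X_k+\tau F(X_k,Q_k).
\end{equation}
With $V_k:=\Delta_{h_k}X_{k+1}$ and the conformal structure of $h_k$, we get a datum $\mathbf X_k=(\Sigma,h_k,X_k,V_k)$. For $k\tau\le t<(k+1)\tau$ we set
\[ \mu^\tau_t:=(X_k)_*(J_k\nu_k),\qquad T^\tau_t:=(X_k)_\#[\Sigma]. \]

\begin{thm}[convergence of Dziuk's scheme]\label{scheme}
Every sequence $\tau\to0$ has a subsequence along which $(\mu^\tau_t,T^\tau_t)$ converges, for all $t\ge0$, to a parametrized Brakke flow. The limit starts from $(\mu_{\Phi_0},T_{\Phi_0})$ and has $\gamma(t)\le\genus(\Sigma)$ for a.e. $t$. The H\"older constant of $T_t$ on $[0,\bar t\,]$ is bounded in terms of $M$, $\bar t$ and an upper bound for the area of $\Phi_0$.
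\end{thm}

\begin{proof}
We verify the hypotheses of Lemma \ref{closure}. All sums are over $k\tau\le\bar t$. Within one step we drop the index $k$, use a prime for quantities related to $X_{k+1}$, and take all norms and integrals with respect to $h=h_k$. Let $\delta:=X'-X=\tau(V+F)$. The maximum principle gives $\|X'\|_{L^\infty}\le\|X\|_{L^\infty}+C\tau$, so the supports are bounded.

\emph{Step 1: energy estimate.} Since $\frac12|dX|^2\le1$,
\begin{equation}\label{jac}
J'\le\tfrac12|dX'|^2\le1+\ang{dX',d\delta}-\tfrac12|d\delta|^2.
\end{equation}
We integrate this and use $\int\ang{dX',d\delta}=-\tau\int V\cdot(V+F)$. The result is
\[ A_{k+1}+\frac\tau2\int|V|^2+\frac12\int|d\delta|^2\le(1+C\tau)(A_k+\tau^2). \]
It follows that
\begin{equation}\label{energy}
A_k\le C,\qquad\sum_k\int\big(\tau|V|^2+|d\delta|^2\big)\le C,\qquad\sum_k\int|\delta|^2\le C\tau.
\end{equation}
On $[k\tau,(k+1)\tau)$ let $W(t):=\int(|V|^2+\tau^{-1}|d\delta|^2)$. Then (a) holds. So does (b), because $\int(1-J)\le\tau^2$ and
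\[ \Big|\int(\ang{dX,dv}+V\cdot v)\Big|=\Big|\int\ang{d\delta,dv}\Big|\le(\tau W)^{1/2}\|dv\|_{L^2}. \]

\emph{Step 2: cubic estimate.} Multiply the equation $\tau^{-1}\delta-\Delta_h\delta=\Delta_hX+F$ by $|\delta|\delta$ and integrate. We have $\ang{d\delta,d(|\delta|\delta)}\ge|\delta||d\delta|^2$, while $|dX|$ and $|F|$ are bounded. Hence
\[ \int\big(\tau^{-1}|\delta|^3+|\delta||d\delta|^2\big)\le C\int\big(|\delta|^2+|\delta||d\delta|\big). \]
By \eqref{energy} and Cauchy--Schwarz, the numbers
\[ r_k:=\tau^2+\int\big(|\delta|^2+|\delta||d\delta|+|\delta||d\delta|^2+\tau^{-1}|\delta|^3\big) \]
therefore satisfy $\sum_kr_k\le C\sqrt\tau$.

\emph{Step 3: discrete Brakke inequality.} Multiply \eqref{jac} by $\phi(X')\ge0$ and integrate by parts. With $Q':=dX'(dX')^*$ we get
\[ \int\phi(X')J'\le\int\big(\phi(X')-\phi(X')\,V\cdot\delta-Q'\nabla\phi(X')\cdot\delta\big). \]
On the right-hand side we use the estimates
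\begin{gather*}
|\phi(X')-\phi(X)-\nabla\phi(X)\cdot\delta|\le C|\delta|^2,\qquad|Q'-Q|\le C(|d\delta|+|d\delta|^2),\\
|V||\delta|^2\le\tau^{-1}|\delta|^3+C|\delta|^2,\qquad\textstyle\int(1-J)\le\tau^2.
\end{gather*}
They give
\[ \int\phi(X')J'-\int\phi(X)J\le\tau\BB(\mathbf X_k,\phi)+C_\phi r_k. \]
Summing over $k$ proves (c).

\emph{Step 4: motion of the cycles.} The affine homotopy between $X$ and $X'$ gives a $3$-current with boundary $X'_\#[\Sigma]-X_\#[\Sigma]$ and mass at most
\[ \int|\delta|(1+|d\delta|)^2\le\tau\int|V+F|+Cr_k. \]
By \eqref{energy} and Cauchy--Schwarz, $\FF(T^\tau_t-T^\tau_s)\le C(|t-s|+\tau)^{1/2}$. This is (d), and the constant has the stated dependence.
\end{proof}

\section{The flow with nonincreasing genus}\label{mainsec}

In a limit of the scheme, a handle might collapse and reappear later. We prevent this by restarting the flow when the genus drops.

\begin{lemma}[restarting]\label{restart}
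Consider a parametrized Brakke flow, or a classical flow on $[0,t_*)$. Suppose that at times $s_j\to s<\infty$ it is induced by closed weak branched immersions of genus at most $m$. Then there is a parametrized Brakke flow which agrees with the given one on $[0,s)$ and has $\gamma(t)\le m$ for a.e. $t>s$.
\end{lemma}

\begin{proof}
Follow the given flow on $[0,s_j]$, and continue it by Theorem \ref{scheme} from the given immersion. This defines a sequence of parametrized Brakke flows, with uniformly bounded supports. By \eqref{brakkeM} with $\phi=1$, their masses and the integrals $\iint|H^M|^2\,d\mu^j_t\,dt$ are at most $\mu_0(1)$.

We apply Lemma \ref{closure}, using parametrizations of least genus as data and taking $W_j(t):=\int|H_{\mu^j_t}|^2\,d\mu^j_t$. Conditions (a) and (c) are clear, as $H=H^M-F$. For (b), only the number of components needs a comment. It is at most $W_j(t)/c_0$, by (F2) applied to each component with radius tending to infinity. The constants in (d) are uniform by Theorem \ref{scheme}. For a classical flow we also use $\FF(T_t-T_{t'})\le\int_{t'}^t\int|H^M|\le\mu_0(1)|t-t'|^{1/2}$. The limit has the required properties.
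\end{proof}

\begin{thm}[continuation past singularities]\label{main}
Let $\Sigma$ be a closed oriented surface, smoothly immersed in $M$. Its classical flow on $[0,t_*)$ extends to a parametrized Brakke flow such that, on $(t_*,\infty)$, the function $\gamma$ agrees a.e. with a nonincreasing function bounded by $\genus(\Sigma)$.
\end{thm}

\begin{proof}
We can assume $t_*<\infty$. Let $t_0:=t_*$ and $m:=\genus(\Sigma)$. Lemma \ref{restart}, with $s_j\uparrow t_*$, gives an extension with $\gamma\le m$ a.e. on $(t_0,\infty)$.

Suppose inductively that we have an extension and times $t_0\le\dots\le t_i$ such that $\gamma=m-l$ a.e. on $(t_l,t_{l+1})$ for $l<i$, and $\gamma\le m-i$ a.e. on $(t_i,\infty)$. If $\gamma(t)\ge m-i$ for all $t>t_i$, we are done. Otherwise let
\[ t_{i+1}:=\inf\{t>t_i:\gamma(t)<m-i\}. \]
Then $\gamma=m-i$ a.e. on $(t_i,t_{i+1})$. By Lemma \ref{restart} we can modify the flow on $[t_{i+1},\infty)$ so that $\gamma\le m-i-1$ a.e. there. The genus is nonnegative, so the process stops after at most $m$ steps.
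\end{proof}

\begin{rmk}[curvature estimate]
If $M=\R^q$, then \eqref{gb}, \eqref{brakkeM} and Lemma \ref{locality} show that the parametrizations of least genus satisfy, for every $t>0$,
\[ \int_0^t\int|\mathrm{I\!I}|^2\,dA\,dr\le\mu_0(1)+8\pi t\genus(\Sigma). \]
\end{rmk}

\section{Applications to singularities and to the long time limit}\label{appsec}

In this section $(\mu_t,T_t)$ is a parametrized Brakke flow with $\gamma(t)\le m$ for a.e. $t$.

Given $x_0\in M$, $t_0>0$ and $r_j\to0$, let $\mu^j_t(E):=r_j^{-2}\mu_{t_0+r_j^2t}(x_0+r_jE)$. We recall the following consequences of Huisken's monotonicity formula, valid for any integral Brakke flow in $M$ (see \cite{ilmsing,whitestrat}). The measures $\mu^j_t$ have locally uniformly bounded mass. A subsequence converges for every $t$ to a Brakke flow $(\mu'_t)$ in $T_{x_0}M$, called a \emph{tangent flow}. For $t<0$, $\mu'_t$ is the dilation of $\mu'_{-1}$ by the factor $\sqrt{-t}$, and $H_{\mu'_{-1}}(x)=-\frac12x^\perp$.

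\begin{thm}[regularity of all tangent flows]\label{tangent}
For every tangent flow and every $R>0$, the restriction of $\mu'_{-1}$ to $B_R(0)$ is induced by a smooth proper branched conformal immersion $\Phi:S'\to B_R(0)$, with $\genus(S')\le m$ and $H=-\frac12\Phi^\perp$.
\end{thm}

\begin{proof}
Apply the rescaled inequality \eqref{brakkeM} to the square of a cut-off function. It shows that $\int_{-2}^{-1}\int_{B_{4R}}|H_{\mu^j_t}|^2\,d\mu^j_t\,dt$ is bounded. By Fatou's lemma we can fix $t\in(-2,-1)$ and a subsequence such that $\mu^j_t$ is induced by a closed weak branched immersion $\Phi_j$ of genus at most $m$, with $\int_{\Phi_j^{-1}(B_{4R})}(1+|H_j|^2)\,dA_j$ bounded. We discard the components which do not meet $B_{3R}$. By (F2), the number of the remaining ones is bounded.

Choose $\chi\in C^\infty_c(B_{4R},[0,1])$ with $\{\chi=1\}=\bar B_{3R}$, and let
\[ G(x):=(\chi(x)x,1-\chi(x))\in\R^{q+1},\qquad U:=\R^{q+1}\setminus G(\R^q\setminus B_{3R}). \]
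The set $U$ is open, $G^{-1}(U)=B_{3R}$, and $G(x)=(x,0)$ on this ball. Let $X_j:=G\circ\Phi_j$, and let $h_j$ be the least conformal metric with $X_j^*g_{\R^{q+1}}\le h_j$. Its area is at most $C\mu^j_t(B_{4R})$. Let $V_j:=(H_j,0)$ on $\Phi_j^{-1}(B_{3R})$ and $V_j:=0$ elsewhere. These data are admissible in $U$.

By Theorem \ref{cpt}, the restriction of $\mu'_t$ to $B_{2R}$ is induced by a proper weak branched immersion of genus at most $m$. After a dilation and a restriction, we get such a map $\Phi$ for $\mu'_{-1}$ in $B_R$. By Lemma \ref{locality} it has $H=-\frac12\Phi^\perp$, that is,
\[ \Delta\Phi=-\frac14|\nabla\Phi|^2\Phi+\frac12\sum_\alpha(\Phi\cdot\de_\alpha\Phi)\,\de_\alpha\Phi. \]
Since $\Phi$ is locally Lipschitz, elliptic regularity shows that it is smooth.
\end{proof}

In particular, triple junctions never occur as tangent flows, with any multiplicity.

\begin{corollary}[size of the nonplanar set]
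Outside a subset of spacetime of parabolic Hausdorff dimension at most $1$, every point has a tangent flow which, for $t<0$, is a finite sum of planes with integer multiplicities.
\end{corollary}

\begin{proof}
By White's stratification theorem \cite{whitestrat}, outside such a subset some tangent flow is either a static cone or invariant under a two-dimensional group of spatial translations. In both cases the map $\Phi$ of Theorem \ref{tangent} has $H=0$, and hence $\Phi^\perp=0$. Differentiating the last identity gives $\mathrm{I\!I}(\Phi,\cdot)=0$. As $\mathrm{I\!I}$ is traceless, it vanishes. So each component is a proper conformal map onto a flat disc, and it covers this disc with constant multiplicity.
\end{proof}

\begin{corollary}[limit at infinite time]\label{infinity}
Assume that $M$ is closed. Along some sequence $t_j\to\infty$, the pair $(\mu_{t_j},T_{t_j})$ converges to $(\mu_\Phi,T_\Phi)$, where $\Phi$ is a smooth closed branched minimal immersion into $M$, of genus at most $m$. The cycle $T_\Phi$ is homologous to $T_0$ in $M$. In particular, the limit can be empty only if $T_0$ is null-homologous.
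\end{corollary}

\begin{proof}
By \eqref{brakkeM} we can choose $t_j\to\infty$ with $\gamma(t_j)\le m$ and $\BB(\Phi_{t_j},1)=-\int|H^M|^2\,dA\to0$. As in the proof of Lemma \ref{restart}, the sequence $(\Phi_{t_j})$ is admissible. The limit $\Phi$ given by Theorem \ref{cpt} takes values in $M$ and has $\BB(\Phi,1)\ge0$, so $H^M=0$. Thus $\Phi$ is a Lipschitz conformal harmonic map, and hence it is smooth. Finally, the homology class of an integral cycle in $M$ is locally constant for the flat norm \cite{ff}.
\end{proof}

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{definition}{0}
\setcounter{equation}{0}

We prove here the version of the standard bubble decomposition which was used in Theorem \ref{cpt}. It concerns only measures, and no energy gap is assumed.

Let $S_j$ be closed Riemann surfaces of genus at most $\gamma$, with a bounded number of components. Let $\nu_j$ be absolutely continuous measures on them, of bounded mass. A \emph{neck} is a sequence of annuli in $S_j$, conformal to $[0,\ell_j]\times S^1$ with $\ell_j\to\infty$, whose two ends of any fixed length have infinitesimal measure. A \emph{cap} is a sequence of discs in $S_j$, conformally identified with the unit disc, in which $\{|z|>r\}$ has infinitesimal measure for every $r>0$. The \emph{mass} of a neck or a cap is the limit of its measure.

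\begin{lemma}[decomposition at a given threshold]\label{decomp}
Let $a>0$. Along a subsequence, there exist a closed Riemann surface $S$ of genus at most $\gamma$, a finite set $P\subset S$, compact domains $K_j$ exhausting $S\setminus P$ and orientation preserving embeddings $\varphi_j:K_j\to S_j$ such that:
\begin{itemize}
\item[(i)] the maximal dilatation of $\varphi_j$ tends to $1$;
\item[(ii)] the measures $\varphi_j^*\nu_j$ converge weakly on $S\setminus P$, together with their total masses, to a measure $\nu_\infty$ all of whose atoms have mass less than $a$;
\item[(iii)] up to a set of infinitesimal measure, $S_j\setminus\varphi_j(K_j)$ is the union of a fixed number of disjoint necks, each of mass at most $a$.
\end{itemize}
\end{lemma}

\begin{proof}
We first describe an operation that we call \emph{trimming}. Suppose that we have embeddings $\varphi_j$ of an exhaustion of $S\setminus P$, whose dilatation tends to $1$ locally uniformly. Pass to a weak limit of $\varphi_j^*\nu_j$, and add to $P$ its finitely many atoms of mass at least $a$. Let $K_j$ be the complement of the coordinate discs of radius $r_j$ about the points of $P$. If $r_j\to0$ slowly enough, then (i) and (ii) hold, and the images of the annuli $\{r_j^2<|z|<r_j\}$ have infinitesimal measure and diverging modulus.

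By Gr\"otzsch's module theorem \cite[Section II.1]{lehto}, a complementary annulus bordered on both sides by such annuli is a neck. Likewise, a complementary disc bordered by one of them is a cap.

Now mark three points on each component of $S_j$ and apply the Deligne--Mumford compactness theorem \cite[Chapter IV]{hummel}. It gives embeddings as above, where $S$ is the normalization of a nodal surface, so that $\genus(S)\le\gamma$. The complements of their images are collars and neighborhoods of the marked points. After trimming, we are left with finitely many necks and caps. We subdivide those of mass $m>a$, each time adding a sphere to $S$.

\emph{Case 1: a neck.} Choose $s_j$ such that $[0,s_j]\times S^1$ carries half of its measure. Then $s_j\to\infty$ and $\ell_j-s_j\to\infty$. Translation by $s_j$ gives conformal embeddings of an exhaustion of $\R\times S^1$, a twice punctured sphere. After trimming, what remains consists of two necks of mass at most $m/2\le m-a/2$, and finitely many caps of mass at most $m$.

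\emph{Case 2: a cap.} Extend its measure by zero to $\C$, and choose a Euclidean disc of least radius among those of measure $a/2$. Its center and its radius tend to zero. Rescaling it to the unit disc gives conformal embeddings of an exhaustion of $\C$. The limit measure has mass at least $a/2$ and, by the minimality of the radius, no atom of mass greater than $a/2$. After trimming, what remains is one neck of mass at most $m-a/2$.

Along each branch of this process, the mass drops by at least $a/2$ every two steps. So the process ends after finitely many subdivisions. Finally, a cap of mass at most $a$ becomes a neck once we remove a sufficiently small disc about its center.
\end{proof}

\end{document}
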